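\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\lk}{\operatorname{lk}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Triangulations of CAT($\kappa$) manifolds]{CAT($\kappa$) manifolds are triangulable and CAT(0) manifolds are collapsible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a topological manifold carries a metric with an upper curvature bound if and only if it can be triangulated, and a CAT(0) metric if and only if it has a collapsible triangulation. In particular, every CAT(0) manifold is homeomorphic to a CAT(0) cube complex.
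\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Which topological manifolds carry a CAT(0) metric? The problem goes back to Gromov \cite{Gro}, who asked whether the Cartan--Hadamard theorem holds for synthetic curvature bounds. Up to dimension four, the only such manifolds are the Euclidean spaces. The four-dimensional case is a theorem of Lytchak, Nagano and Stadler \cite{LNS}, which builds on work of P.~Thurston \cite{Thu} and has been extended to Busemann convex metrics by Fujioka and Gu \cite{FG}. In higher dimensions there are many other examples \cite{DJ,AG}, and they are constructed from polyhedra.

Lytchak, Nagano and Stadler asked whether some CAT(0) manifold fails to admit a piecewise Euclidean CAT(0) metric. They also asked for a characterization of the manifolds which admit a CAT(0) metric \cite[Section 1.2]{LNS}. We answer both questions in all dimensions.

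Manifolds are connected and have no boundary. A simplicial complex is called \emph{collapsible} if it is built from a vertex by a finite or infinite sequence of elementary expansions.

\begin{thm}\label{thm_cat0}
For a topological manifold $M$ the following are equivalent.
\begin{enumerate}
\item $M$ carries a CAT(0) metric.
\item $M$ carries a piecewise Euclidean CAT(0) metric.
\item $M$ is homeomorphic to a CAT(0) cube complex.
\item $M$ has a collapsible triangulation.
\end{enumerate}
\end{thm}

The same construction solves the problem for local curvature bounds.

\begin{thm}\label{thm_cba}
For a topological manifold $M$ the following are equivalent.
\begin{enumerate}
\item $M$ carries a metric with an upper curvature bound.
\item $M$ carries a piecewise spherical CAT(1) metric.
\item $M$ is homeomorphic to a simplicial complex.
\end{enumerate}
\end{thm}

\subsection{Related statements: the contractible case}
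The equivalence of (2), (3) and (4) in Theorem~\ref{thm_cat0} is due to Adiprasito--Benedetti \cite{AB} and Adiprasito--Funar \cite{AF1,AF2}. The new implication is the one from (1) to (4). It shows that the restrictions found in \cite[Theorem 1]{AF1} for the ends of polyhedral CAT(0) manifolds apply to all CAT(0) manifolds.

In dimension four, every triangulation of a manifold is PL. Hence Theorem~\ref{thm_cat0} and Stone's theorem on PL manifolds \cite{Sto} give back the main result of \cite{LNS}, which is not used in our proof.

Theorem~\ref{thm_cat0} is a statement about the topological type. We do not claim that the polyhedral metric is close to the given one, or that it is invariant under the given isometries.

\subsection{Related statements: the closed case}
In Theorem~\ref{thm_cba}, the implication from (3) to (2) is a theorem of Berestovskii \cite{Ber}. The triangulation cannot be required to be PL, even under non-positive curvature \cite[Section 5a]{DJ}.

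Galewski--Stern \cite{GS} and Matumoto \cite{Mat} showed that a closed manifold $M$ of dimension at least five is triangulable precisely when the Bockstein of its Kirby--Siebenmann class vanishes in $H^5(M;K)$. Here $K$ is the kernel of the Rokhlin homomorphism. By Theorem~\ref{thm_cba}, this class is also the complete obstruction to the existence of a metric with an upper curvature bound. The non-triangulability results of Manolescu \cite{Man} and Davis--Fowler--Lafont \cite{DFL} now give:

\begin{cor}
For every $n\geq5$ there is a closed topological $n$-manifold which carries no metric with an upper curvature bound. For $n\geq 6$ it can be chosen aspherical.
\end{cor}

\subsection{Singular spaces}
As in \cite{LN1}, a \emph{GCBA space} is a separable, locally compact, locally geodesically complete space with an upper curvature bound. The local topology of these spaces was studied by Lytchak and Nagano \cite{LN1,LN2}. Kleiner \cite{Kle} observed that they can fail to be triangulable already in dimension two. Our main theorems follow from the next result, according to which this failure disappears after small contractible subsets are shrunk to points.

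\begin{thm}\label{thm_main}
Let $X$ be a GCBA space of finite dimension $n$ and let $\mathcal U$ be an open cover of $X$. Then there are a locally finite simplicial complex $P$ of dimension at most $n$ and a proper surjective map $\varphi:X\to P$ with the following properties.
\begin{enumerate}
\item Every fiber of $\varphi$ is contractible and lies in a member of $\mathcal U$.
\item If $X$ is a topological manifold, then $P$ is homeomorphic to $X$.
\item If $X$ is CAT(0), then $P$ is collapsible.
\end{enumerate}
\end{thm}

\subsection{Comment on strategy and technique}
At each of its points, $X$ resembles a cone on all sufficiently small scales, but there is no scale which works at all points. We cover $X$ by balls $B_{r_i}(x_i)$ on whose scale $X$ resembles a cone. Any two radii are either comparable or of very different size. The complex $P$ is the nerve of the \emph{power diagram} of these balls. Its $i$-th cell is the set where $d(x_i,\cdot)^2-r_i^2$ is smallest.

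In a blow-up, all nearby centers and all nearby larger spheres split off Euclidean factors. So the cells are described by linear algebra, however singular $X$ may be. For generic radii, all non-empty intersections of cells turn out to be contractible, and this persists when the radii are perturbed. The perturbed intersections are the fibers of $\varphi$. If $X$ is CAT(0), then $P$ is collapsed by a variant of the line shellings of Bruggesser and Mani \cite{BM}.

Several other ingredients are borrowed. Generic weights were used in \cite{CDEFT} to remove degenerate Delaunay simplices. Delaunay triangulations of Riemannian manifolds were constructed in \cite{BDG}, and \cite{BDGM} shows that density of the centers alone does not suffice. That two cone points force a splitting is the principle behind quantitative stratification \cite{CN}. The successive approximation in Lemma~\ref{lem_retr} is modeled on the treatment of strainer maps in \cite{BGP,LN1}.

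\section{Preliminaries}

\subsection{Spaces with an upper curvature bound}
Our general references are \cite{BH,LN1}. CAT($\kappa$) spaces are complete. We write $d_x=d(x,\cdot)$, and $B_r(x)$ for the open ball. Geodesics have constant speed. A function is \emph{affine} if its restriction to every geodesic is affine.

A manifold with an upper curvature bound is GCBA \cite[Theorem 1.5]{LS}. In a GCBA space $X$, the rescalings of $X$ at a point $x$ converge to the tangent cone $T_xX$ in the pointed Gromov--Hausdorff topology \cite[Corollary 5.7]{LN1}.

\subsection{Cones}\label{subsec_cones}
Let $Y$ be a geodesically complete CAT(0) space of geometric dimension at most $n$, which is a Euclidean cone with tip $0$. Set $|q|=d(0,q)$ and $2\langle p,q\rangle=|p|^2+|q|^2-d(p,q)^2$. Along any unit speed geodesic, $|\cdot|^2$ is a quadratic polynomial with leading coefficient one. If $|v|=1$, then $-\langle v,\cdot\rangle$ is the Busemann function of the ray through $v$.

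By \cite[II.6.15]{BH} we have $Y=E\times C$, where $E$ is a Euclidean space which contains every line factor of $Y$. Here $\dim E\leq n$ and $C$ is a cone. For $q=(v,c)\in E\times C$ we put
\[\bar q=(v,|c|)\in E\times\R .\]
The image $\bar Y$ of this map is $E\times[0,\infty)$, or $E$ if $C$ is a point. Every point of $Y$ lies in a convex subset which is mapped isometrically onto $\bar Y$.

\begin{lem}\label{lem_split}
Let $b:Y\to\R$ be affine and $1$-Lipschitz. Assume that at every point there starts a geodesic along which $b$ decreases with slope one. Then $b(q)=b(0)-\langle v,\bar q\rangle$ for a unit vector $v\in E$.
\end{lem}

\begin{proof}
Extend these geodesics to lines. The level sets of $b$ are closed and convex, and the lines realize the nearest point projections between them. These projections are $1$-Lipschitz and mutually inverse, so the lines are parallel. By \cite[II.2.14]{BH}, $Y$ splits off a line with coordinate $b$.
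\end{proof}

\subsection{Limits}
Most of our proofs argue by contradiction along a sequence of parameters $\delta=\delta_l\to0$. In such an argument, points, numbers and functions depend on $l$, and we suppress this index. Limits are taken along a fixed non-principal ultrafilter, and assertions are meant for almost all $l$ with respect to it. \emph{Constants} do not depend on $l$.

We write $A=O(B)$ if $|A|\leq cB$ for some constant $c$, and $A=o(B)$ if this holds for every constant $c>0$. An estimate of this kind which holds for every sequence of points holds uniformly, as one sees by choosing a nearly worst point for each $l$.

\section{Geometric topology}

\subsection{Cell-like maps}
A proper map with non-empty contractible fibers is cell-like. We need the following classical facts.

\begin{thm}\label{thm_ce}
Let $\varphi:M\to P$ be a proper cell-like map from a topological $n$-manifold onto a finite-dimensional, locally finite simplicial complex.
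\begin{enumerate}
\item For every open $O\subset P$, the map $\varphi:\varphi^{-1}(O)\to O$ is a homotopy equivalence. The link of every vertex of $P$ is a closed homology $(n-1)$-manifold with the homology of $\mathbb S^{n-1}$.
\item If $n\leq2$, or if all vertex links are simply connected, then $P$ is homeomorphic to $M$.
\end{enumerate}
\end{thm}

Part (1) follows from \cite{Lac} and Alexander duality. In (2), the complex $P$ is a topological manifold. This is elementary for $n\leq 3$, it is the Poincar\'e conjecture for $n=4$, and it is the theorem of Cannon and Edwards for $n\geq5$, see \cite{Can}, \cite[p.~119]{Edw}. A proper cell-like map between $n$-manifolds is a limit of homeomorphisms. This is classical for $n\leq2$, follows from \cite{Arm} and the Poincar\'e conjecture for $n=3$, and is proved in \cite{Qui} for $n=4$ and in \cite{Sie} for $n\geq5$.

\subsection{Collapsibility}
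Collapsible complexes are non-empty by definition. If the link of a vertex $v$ in a finite complex $K$ is collapsible, then $K$ collapses onto the full subcomplex spanned by the other vertices. For infinite complexes, our notion of collapsibility is called \emph{arborescence} in \cite{AF2}.

\begin{thm}[{\cite[Theorem 2]{AF1}, \cite[Corollary 2]{AF2}}]\label{thm_cube}
Every finite-dimensional, locally finite, collapsible simplicial complex is homeomorphic to a CAT(0) cube complex.
\end{thm}

\section{Conical scales}
From now on, $X$ is a GCBA space of dimension $n$ with an open cover $\mathcal U$, and $0<\delta<\frac1{100}$.

\subsection{Definition and basic properties}

\begin{defn}
A number $s>0$ is a \emph{$\delta$-conical scale} at $x\in X$ if the closed ball of radius $2/\delta$ around $x$ in the rescaled space $\frac1s\cdot X$ is a compact CAT($\delta^3$) space, whose pointed Gromov--Hausdorff distance to the corresponding ball in $T_xX$ is less than $\delta$.
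\end{defn}

For given $x$ and $\delta$, all sufficiently small scales are $\delta$-conical at $x$. In the ball of the definition, geodesics are unique and depend continuously on their endpoints, and $d_x^2$ is convex.

For the rest of this section, let $\delta\to0$ and let $s$ be $\delta$-conical at $x$. The ultralimit $(Y,0)=\lim(\frac1s\cdot X,x)$ is called the \emph{blow-up}. It is a Euclidean cone with tip $0$ and a geodesically complete CAT(0) space \cite[Example 4.3]{LN1}. Its geometric dimension is at most $n$ \cite[Lemma 11.1]{Lyt}. So Section~\ref{subsec_cones} applies to it.

\begin{lem}\label{lem_quad}
Let $\ga:[0,1]\to X$ be a geodesic of length $L$ which stays within distance $O(s)$ of $x$. Then, for $t\in[0,1]$,
\[d_x^2(\ga(t))=(1-t)\,d_x^2(\ga(0))+t\,d_x^2(\ga(1))-t(1-t)L^2+o(tLs).\]
\end{lem}

\begin{proof}
Parametrize $\ga$ by arclength $r\in[0,L]$ and extend it to $[-s,L+s]$. After rescaling, the convex functions $d_x^2\circ\ga$ converge to a quadratic polynomial with leading coefficient one. By convexity, their one-sided derivatives converge uniformly on the rescaled interval $[0,L]$. Thus the derivative of $d_x^2(\ga(r))-r^2$ varies by $o(s)$ on $[0,L]$. Integration gives the claim.
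\end{proof}

It will be essential that $L$ may be much smaller than $s$ in this lemma.

\subsection{Distances to arbitrary points}

\begin{lem}\label{lem_far}
Assume that $X$ is CAT(0) and let $z\in X$ be arbitrary.
\begin{enumerate}
\item There is $\zeta\in Y$ with $|\zeta|\leq1$ such that
\[\lim\frac{d_z^2-d_z^2(x)-d_x^2}{s\,(d(z,x)+s)}=-2\langle\zeta,\cdot\rangle .\]
\item Let $\ga:[0,1]\to X$ be a geodesic of length $L\in[s/2,2s]$ from a point $y$ to $x$. Set $e(t)=d_z^2(\ga(t))-d_z^2(y)-t^2L^2$. Then $e(1)-e(t)/t=o(s\,d(z,y))$ for $t\in(0,1]$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is clear if $d(z,x)=O(s)$. Otherwise the limit is twice the limit of $(d_z-d_z(x))/s$. Replace $z$ by the point of the geodesic $xz$ at distance $Ts$ from $x$. By triangle comparison, this changes the latter limit on any bounded set by an amount which tends to zero as $T\to\infty$. Hence that limit is the Busemann function of a ray starting at $0$.

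(2) We may assume that $D=d(z,y)>0$. The function $e$ is convex and $e(0)=0$. Therefore
\[0\leq e(1)-e(t)/t\leq e(1)-e'(0)=2LD(\cos\alpha-\cos\tilde\alpha),\]
where $\alpha$ is the angle and $\tilde\alpha$ the comparison angle at $y$ in the triangle $xyz$. We need to show that $\cos\alpha-\cos\tilde\alpha\to0$. Moving $z$ away from $y$ along an extension of $yz$ preserves $\alpha$ and does not decrease $\tilde\alpha$. So we may assume that $D\geq s$.

Extend $\ga$ to $[-1,1]$. By convexity, $e(1)-e'(0)\leq e(1)+e(-1)$. The geodesics $\ga$ converge to a radial segment of $Y$, along which the limit in (1) is affine. Hence $e(1)+e(-1)=o(sD)$.
\end{proof}

\section{Generic power diagrams}

\subsection{Definition}
Call $s$ \emph{admissible} at $x$ if it is $\delta$-conical at $x$ and $B_{20s}(x)$ lies in a member of $\mathcal U$. We construct a countable set of \emph{sites}. Each site $i$ has a center $x_i$, a scale $s_i$ and a radius $r_i$ with $s_i^2\leq r_i^2\leq2s_i^2$.

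The construction runs in stages $m=1,2,\dots$. At stage $m$, consider the points at which $\delta^m$ is admissible and which lie in no ball $B_{r_j}(x_j)$ of an earlier stage. Choose a maximal $\delta^m$-separated set of such points and enumerate it. These points are the centers of the sites of scale $\delta^m$. The sites are well-ordered, first by their stage and then by the enumeration. Their radii are chosen in this order by the rule \eqref{eq_generic} below.

Whatever the radii are, the balls $B_{r_i}(x_i)$ cover $X$, since every point has an admissible scale $\delta^m$. Moreover, the family of balls $B_{20s_i}(x_i)$ is locally finite. For a single stage this follows from separation and from the compactness in the definition of conical scales. In addition, any compact set is covered after finitely many stages and then contains no further centers.

In particular, the set
\[N_i=\{j\text{ earlier than }i\ :\ |d(x_i,x_j)-r_j|\leq10s_i\}\]
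is finite. For a finite set $\si$ of sites, let $Q_\si$ be the matrix with entries
\[Q_{jk}=\frac{r_j^2+r_k^2-d(x_j,x_k)^2}{2s_js_k},\qquad j,k\in\si .\]
For $J\subset N_i$, the determinant of $Q_{J\cup i}$ is a polynomial $D_J$ of degree at most two in $t=r_i^2/s_i^2$. For any such polynomial $D$, the set of $t\in[1,2]$ with $|D(t)|<c\max_{[1,2]}|D|$ has measure at most a universal multiple of $\sqrt c$, by Lagrange interpolation. Hence there are universal numbers $c(N)>0$ such that we can choose $r_i$ with
\begin{equation}\label{eq_generic}
|\det Q_{J\cup i}|\geq c(|N_i|)\cdot\max_{[1,2]}|D_J|\qquad\text{for all }J\subset N_i .
\end{equation}

For each $\delta$ we fix one such system of sites. We set
\[f_i=d_{x_i}^2-r_i^2,\qquad f=\min_if_i<0 .\]
For a non-empty finite set $\si$ of sites, the \emph{face} $V_\si$ is the compact set on which $f_i=f$ for all $i\in\si$. It lies in $B_{r_i}(x_i)$ for each $i\in\si$. The sets $\si$ with $V_\si\neq\emptyset$ form a locally finite simplicial complex $P$. We denote by $x_\si$ and $s_\si$ the center and the scale of the last site in $\si$. Thus $s_\si=\min_{i\in\si}s_i$.

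\subsection{Blow-ups}\label{subsec_blow}
Let $\delta\to0$ and choose a site, denoted by $0$. Write $x=x_0$ and $s=s_0$, and let $Y=E\times C$ be the blow-up. We identify two sequences of sites if they agree for almost all $l$.

A site $j$ is called \emph{nearby} if $s_j\geq s$ and $d(x,x_j)-r_j=O(s)$. A nearby site is \emph{round} if $s_j=s$. Otherwise $s_j\geq s/\delta$, and the site is \emph{flat}. For nearby $j$, we define
\[e_j=\lim\frac s{s_j},\qquad F_j=\lim\frac{f_j}{ss_j},\qquad U_j=\lim\frac{f_j-f_0}{ss_j}=F_j-e_jF_0 .\]
So $e_j=1$ for round sites and $e_j=0$ for flat sites. We have $F_0(q)=|q|^2-\rho^2$, where $\rho=\lim r_0/s$.

Put $u_j=f_j-f_0$. Let $\ga:[0,1]\to X$ be a geodesic within distance $O(s)$ of $x$. Lemma~\ref{lem_quad}, applied at $x$ and at $x_j$, gives
\begin{equation}\label{eq_affine}
u_j(\ga(t))=(1-t)\,u_j(\ga(0))+t\,u_j(\ga(1))+o(tss_j).
\end{equation}
Hence $U_j$ is affine. If $j$ is round, then $U_j$ equals $-2\langle\lim x_j,\cdot\rangle$ up to an additive constant. If $j$ is flat, then $U_j$ is a positive multiple of $\lim(d_{x_j}-r_j)/s$. In both cases Lemma~\ref{lem_split} provides a vector $\nu_j\in E$ with
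\[U_j(q)=U_j(0)-2\langle\nu_j,\bar q\rangle .\]
For round $j$ we have $\nu_j=\lim x_j$. For flat $j$ we have $|\nu_j|=\lim r_j/s_j$, and geodesics towards $x_j$ converge to rays with direction $\nu_j$. In particular, all $F_j$ and $U_j$ are polynomials in $\bar q$.

\subsection{Transversality}

\begin{lem}\label{lem_trans}
Let $\tau$ be a finite set of nearby sites with $|N_j|=O(1)$ for $j\in\tau$. Let $p\in Y$ and $\lambda\geq0$. Assume either that $F_j(p)=-e_j\lambda$ for all $j\in\tau$, or that all sites in $\tau$ are flat. Then the vectors
\[(\nu_j-e_j\bar p,\ e_j\sqrt\lambda)\in(E\times\R)\times\R,\qquad j\in\tau,\]
are linearly independent.
\end{lem}

\begin{proof}
We first show that their Gram matrix is $\lim Q_\tau$. Put $\xi_j=\nu_j-e_j\bar p$ and choose $y\to p$. Let $j,k\in\tau$ with $s_j\geq s_k$. Let $\ga:[0,1]\to X$ be the geodesic from $y$ to $x_k$, let $L$ be its length and set $t=s/s_k$. Whether $k$ is round or flat, $tL/s\to|\xi_k|$, and $\ga(t)$ converges to a point $q$ with $\bar q=\bar p+\xi_k$. Hence
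\[F_j(q)-F_j(p)=e_j|\xi_k|^2-2\langle\xi_j,\xi_k\rangle .\]
On the other hand, Lemma~\ref{lem_quad} at $x_j$ gives
\begin{align*}
f_j(\ga(t))-f_j(y)&=t^2L^2+t\,\bigl(f_j(x_k)-f_j(y)-L^2\bigr)+o(ss_j)\\
&=t^2L^2-t\,\bigl(2s_js_kQ_{jk}+f_j(y)+f_k(y)\bigr)+o(ss_j).
\end{align*}
Dividing by $ss_j$ and comparing, we obtain
\[\lim Q_{jk}=\langle\xi_j,\xi_k\rangle-\tfrac12\bigl(e_kF_j(p)+e_jF_k(p)\bigr)=\langle\xi_j,\xi_k\rangle+e_je_k\lambda .\]

Now we prove $\lim\det Q_\tau\neq0$ by induction on $|\tau|$. Let $i$ be the last site in $\tau$ and put $J=\tau\setminus i$. Then $d(y,x_i)\leq2s_i$ and $|d(y,x_j)-r_j|\leq2s_i$ for $j\in J$. If $i$ is round, this follows from the assumption on the values $F_j(p)$. If $i$ is flat, it follows from $s=o(s_i)$. Thus $J\subset N_i$.

By induction, the Gram matrix $A=\lim Q_J$ is positive definite. The polynomials $D_J$ converge to
\[\det A\cdot\bigl(t-b(t)^{T}A^{-1}b(t)\bigr),\]
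where the vector $b(t)$ depends affinely on $t$. This polynomial is negative for $t<0$, so it does not vanish identically. Now \eqref{eq_generic} implies $\lim\det Q_\tau\neq0$.
\end{proof}

\begin{lem}\label{lem_bound}
If $\delta$ is small enough, then $|N_i|\leq25^n+n$ for all sites $i$.
\end{lem}

\begin{proof}
Otherwise, let $\delta\to0$ and blow up at the first site $i$ which violates the bound. The elements of $N_i$ are nearby and satisfy the bound. By Lemma~\ref{lem_trans}, the vectors $\nu_j\in E$ of the flat ones are independent, so at most $n$ are flat. The vectors $\nu_j$ of the round ones form a $1$-separated subset of a ball of radius $12$ in $E$, so at most $25^n$ are round. This is a contradiction.
\end{proof}

Hence the assumption on $N_j$ in Lemma~\ref{lem_trans} always holds. In every blow-up there are at most $n$ flat sites, and the vectors $\nu_j$ of the round sites are $1$-separated. Consequently, all but finitely many $U_j$ are positive on any given bounded set.

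Let $\si$ be a finite set of nearby sites which contains $0$. We add an index $\infty$ and put $U_\infty=-F_0$. The \emph{limit face} $W_\si\subset Y$ is defined by
\[U_j=0\ \text{ for }j\in\si,\qquad U_j\geq0\ \text{ for all other nearby $j$ and for }j=\infty .\]
It is the preimage of a compact convex set $\bar W_\si\subset\bar Y$. A point of $W_\si$ is \emph{strict} if all these inequalities are strict at it. An index $j\neq0$ is \emph{active} at $p\in W_\si$ if $U_j(p)=0$. At the point $p$ we write $\nu_\infty=\bar p$, so that the gradient of every $U_j$ at $\bar p$ is $-2\nu_j$.

\begin{cor}\label{cor_indep}
For $p\in W_\si$, the vectors $\nu_j$ of the active indices are linearly independent. There is a geodesic through $p$ along which the active functions $U_j$ have arbitrarily prescribed derivatives at $p$. In particular, strict points are dense in $W_\si$.
\end{cor}

\begin{proof}
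Apply Lemma~\ref{lem_trans}, with $\lambda=U_\infty(p)$, to the site $0$ and the active sites. Call the resulting vectors $v_j$. Then $v_j-e_jv_0=(\nu_j,0)$. If $\infty$ is active, then $-v_0=(\nu_\infty,0)$. This proves the independence.

If $p\notin E$, we find the geodesic in the flat half-space through $p$ bounded by $E$. If $p\in E$, then all $\nu_j$ lie in $E$, and we find it in $E$.
\end{proof}

\subsection{Faces and links}
Set
\[\eta_j=\delta\cdot\min\{s_k^2\ :\ d(x_k,x_j)\leq2s_j/\delta\}.\]
The minimum is taken over finitely many sites, so $0<\eta_j\leq\delta s_j^2$. A \emph{perturbation} is a family $\theta$ of numbers $\theta_j\in[0,\eta_j]$. Replacing each $f_j$ by $f_j-\theta_j$ in the definition of faces, we obtain \emph{perturbed faces} $V^\theta_\si$.

The main theorems rest on the next two propositions. We prove them in Sections~\ref{sec_faces} and~\ref{sec_links}.

\begin{prop}\label{prop_faces}
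There is $c_0\in(0,1)$ such that the following holds for all sufficiently small $\delta$.
\begin{enumerate}
\item The dimension of $P$ is at most $n$. For every perturbation $\theta$, the face $V_\si^\theta$ is contractible if $\si\in P$ and empty otherwise.
\item For every vertex $j$ of $P$ and every $\theta$, there is $z\in V^\theta_j$ with the following property. Any geodesic $\ga:[0,1]\to X$ from a point of $V_j^\theta$ to $z$ maps $(0,1]$ into the interior of $V_j^\theta$.
\item For every $\si\in P$ there is a point $z_\si\in V_\si$ with
\[f_j(z_\si)-f(z_\si)\geq c_0\,s_\si\max\{s_\si,s_j\}\qquad\text{for all }j\notin\si .\]
\item Let $\si$ consist of at most $n+2$ sites. If some $y\in X$ satisfies $f_j(y)-f(y)\leq c_0\,s_\si s_j$ for all $j\in\si$, then $\si\in P$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop_links}
Let $X$ be CAT(0) and let $\delta$ be sufficiently small. Then the vertices of $P$ can be enumerated as $v_0,v_1,\dots$ such that, for every $k\geq1$, the link of $v_k$ in the full subcomplex spanned by $v_0,\dots,v_k$ is collapsible.
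\end{prop}

\section{Proof of the main theorems}
We fix $\delta$ so small that Propositions~\ref{prop_faces} and~\ref{prop_links} apply.

\subsection{The map to the nerve}
For $y\in X$, there is a unique number $g(y)$ such that the numbers
\[\varphi_j(y)=\frac1{\eta_j}\max\{0,\ g(y)-f_j(y)+\eta_j\}\]
add up to one. It satisfies $g(y)\leq f(y)<0$. Hence $\varphi_j$ vanishes outside $B_{2s_j}(x_j)$. Locally only finitely many sites are involved, so $g$ and all $\varphi_j$ are continuous.

\begin{lem}\label{lem_map}
The functions $\varphi_j$ are the barycentric coordinates of a proper surjective map $\varphi:X\to P$. Every fiber of $\varphi$ is a perturbed face $V_\si^\theta$ with $\si\in P$.
\end{lem}

\begin{proof}
Let $\mu=(\mu_j)$ be a probability vector with finite support $\si$, and put $\theta_j=\eta_j(1-\mu_j)$. Then $\varphi(y)=\mu$ holds if and only if there is a number $g$ with
\[f_j(y)-\theta_j=g\ \text{ for }j\in\si,\qquad f_j(y)-\theta_j\geq g\ \text{ for }j\notin\si .\]
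Thus $\varphi^{-1}(\mu)=V_\si^\theta$. By Proposition~\ref{prop_faces}(1), the image of $\varphi$ is exactly $P$. The preimage of the open star of $j$ lies in the relatively compact ball $B_{2s_j}(x_j)$, so $\varphi$ is proper.
\end{proof}

\subsection{Vertex links}
Assume that $X$ is a topological manifold. We may then refine $\mathcal U$, before the sites are chosen, so that the following holds. Every member of $\mathcal U$ lies in the interior of a closed $n$-disc $D$, and $D$ lies in a convex open ball $B$ in which geodesics are unique and vary continuously.

\begin{lem}\label{lem_simply}
If $X$ is a manifold and $n\geq3$, then the link $L$ of every vertex $j$ of $P$ is simply connected.
\end{lem}

\begin{proof}
Let $V=\varphi^{-1}(j)$ and let $O$ be the preimage of the open star of $j$. By Theorem~\ref{thm_ce}(1), the set $O\setminus V$ is homotopy equivalent to $L$. Choose $D$ and $B$ as above with $O$ in the interior of $D$. Let $z\in V$ be given by Proposition~\ref{prop_faces}(2).

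For $y\in\partial D$, let $\ga_y:[0,1]\to B$ be the geodesic from $y$ to $z$, and let $T(y)\in(0,1)$ be the first time at which it meets $V$. At all later times, $\ga_y$ lies in the interior of $V$. Since $V$ is closed, it follows that $T$ is continuous. For small $\eps>0$, the formula $\psi(y)=\ga_y((1-\eps)T(y))$ defines a map $\psi:\partial D\to O\setminus V$.

In $B\setminus\{z\}$, this map is homotopic to the inclusion, which represents a generator of $H_{n-1}(B\setminus\{z\})=\mathbb Z$. Therefore $\psi$ represents a generator of $H_{n-1}(O\setminus V)=\mathbb Z$. We obtain a map $\mathbb S^{n-1}\to L$ of degree $\pm1$ to the closed homology manifold $L$. It lifts to the universal covering of $L$, which must therefore have only one sheet.
\end{proof}

\subsection{The main results}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Take the map $\varphi$ from Lemma~\ref{lem_map}. The dimension bound and (1) follow from Proposition~\ref{prop_faces}(1) and the admissibility of the scales. Lemma~\ref{lem_simply} and Theorem~\ref{thm_ce}(2) give (2). If $X$ is CAT(0), then by Proposition~\ref{prop_links} the full subcomplex on $v_0,\dots,v_k$ collapses onto the one on $v_0,\dots,v_{k-1}$, for every $k\geq1$. This gives (3).
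\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_cat0}]
A CAT(0) manifold is GCBA, so (1) implies (4) by Theorem~\ref{thm_main}. By Theorem~\ref{thm_cube}, (4) implies (3). Clearly, (3) implies (2) and (2) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_cba}]
By Theorem~\ref{thm_main}, (1) implies (3). The barycentric subdivision of a triangulation is CAT(1) with respect to the all-right spherical metric \cite{Ber}. Hence (3) implies (2), which implies (1).
\end{proof}

\section{Structure of faces}\label{sec_faces}

\subsection{Three kinds of sites}
We work in a blow-up at a site $0$, with the notation of Section~\ref{subsec_blow}. We fix a perturbation $\theta$. In this section, $f_j$, $u_j$, $f$ and $V_\si$ denote the perturbed objects. Every site $j$ is of one of the following kinds.

\begin{itemize}
\item \emph{Nearby sites.} Here $\theta_j\leq\delta s^2$. So the perturbation affects neither the limits $F_j$ and $U_j$ nor the estimate \eqref{eq_affine}.
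\item \emph{Small sites}, those with $s_j<s$. Here $s_j=o(s)$. The function $\min\{f_j,0\}$ is $4s_j$-Lipschitz and bounded below by $-3s_j^2$.
\item \emph{Remote sites}, the remaining ones. Here $f_j(y)/(ss_j)\to+\infty$ whenever $d(x,y)=O(s)$.
\end{itemize}

To verify the last claim, recall that $x$ lies in no ball of an earlier stage. So $d(x,x_j)-r_j\geq-2s$, and thus $(d(x,x_j)-r_j)/s\to+\infty$ for remote $j$. This proves the claim for $\theta=0$. The perturbation is negligible, since either $\theta_j\leq\delta s^2$, or $d(x,x_j)>2s_j/\delta$ and $\theta_j\leq\delta s_j^2$.

\subsection{Retraction onto the set of ties}
Let $\si$ be a finite set of nearby sites with $0\in\si$ and $W_\si\neq\emptyset$. Put $k=|\si|-1$ and
\[G=\Bigl(\frac{u_j}{ss_j}\Bigr)_{j\in\si\setminus0}:X\to\R^k .\]

\begin{lem}\label{lem_retr}
For every constant $R$ there are a constant $c>0$ and a continuous map
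\[\pi:B_{Rs}(x)\cap\{|G|\leq c\}\to G^{-1}(0)\]
with $d(y,\pi(y))=O(s\,|G(y)|)$.
\end{lem}

\begin{proof}
By Corollary~\ref{cor_indep}, the limit of $G$ is surjective. So we find points $q_j^\pm$ at distance $O(s)$ from $x$ such that $G(q_j^\pm)$ converges to plus or minus the $j$-th basis vector. Enlarging $R$, we may assume that these points lie in the convex ball $B_{Rs}(x)$.

Let $y\in B_{Rs}(x)$, and assume that $b=G(y)$ has norm at most one. Starting at $y$, we make one move for each $j\in\si\setminus0$. In this move we travel the fraction $|b_j|$ of the geodesic from the current point to $q_j^-$ if $b_j\geq0$, and to $q_j^+$ if $b_j\leq0$. The endpoint $T(y)$ lies in $B_{Rs}(x)$ and depends continuously on $y$. The total length of the moves is $O(s|b|)$.

By \eqref{eq_affine}, the $j$-th move changes $G$ by $-b_j$ times the $j$-th basis vector, up to an error $O(|b|^2)+o(|b|)$. Hence $|G(T(y))|\leq\frac12|G(y)|$ if $|G(y)|\leq c$ for a small constant $c$. The iterates of $T$ converge uniformly to the required map.
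\end{proof}

If $k=0$, then $\pi$ is the identity.

\subsection{Contractibility of faces}

\begin{lem}\label{lem_contr}
Every strict point of $W_\si$ is a limit of points $z\in G^{-1}(0)$. For any such $z$ there is a constant $c>0$ with
\begin{equation}\label{eq_inner}
f_0(z)\leq-cs^2,\qquad u_j(z)\geq c\,s\max\{s,s_j\}\quad\text{for all }j\notin\si .
\end{equation}
In particular, $z\in V_\si$. Moreover, $V_\si$ is contractible.
\end{lem}

\begin{proof}
To find $z$, apply $\pi$ to any points converging to the strict point. The first inequality holds since $U_\infty$ is positive at that point. For the second, it suffices to consider a single sequence of sites $j\notin\si$. For nearby $j$ it follows from strictness, for small $j$ it follows from the first inequality, and for remote $j$ it is clear.

Strict points exist by Corollary~\ref{cor_indep}, so we can fix such a point $z$. For $y\in V_\si$, let $\ga:[0,1]\to X$ be the geodesic from $y$ to $z$. By \eqref{eq_affine}, we have $G(\ga(t))=o(t)$. Hence $y_t=\pi(\ga(t))$ is defined and satisfies $d(y_t,\ga(t))=o(ts)$. It depends continuously on $(y,t)$, with $y_0=y$ and $y_1=z$. It remains to show that
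\begin{equation}\label{eq_strict}
u_j(y_t)>0\qquad\text{for all }y\in V_\si,\ t\in(0,1],\ j\notin\si .
\end{equation}
Again, we may consider a single sequence of triples $(y,t,j)$. By the convexity of $f_0$ and \eqref{eq_inner},
\begin{equation}\label{eq_down}
f_0(y_t)\leq(1-t)f_0(y)-\tfrac12cts^2<0 .
\end{equation}
This proves \eqref{eq_strict} for remote $j$.

If $j$ is nearby, then \eqref{eq_affine} and \eqref{eq_inner} give $u_j(\ga(t))\geq ctss_j-o(tss_j)$. Since $u_j$ is $O(s_j)$-Lipschitz in the region considered, the same bound holds at $y_t$.

If $j$ is small, put $\hat f=\min\{f_j,0\}$. Then $\hat f(y)\geq f_0(y)$ and $\hat f(y)\geq-3s_j^2$. Since $d(y,y_t)=O(ts)$, we get
\[f_j(y_t)\geq\hat f(y)-O(tss_j)\geq(1-t)f_0(y)-3ts_j^2-O(tss_j).\]
The last two terms are $o(ts^2)$. So \eqref{eq_strict} follows from \eqref{eq_down}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_faces}]
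Otherwise, one of the assertions fails along a sequence with $\delta\to0$ and $c_0\to0$. Let $\si$ be the set of sites for which it fails. If $|\si|>n+2$, then some perturbed face of $\si$ is non-empty, and we replace $\si$ by a subset with $n+2$ elements. In all cases there are a perturbation, possibly zero, and a point $y$ with
\[f_j(y)-f(y)=o(s_\si s_j)\qquad\text{for all }j\in\si .\]

Blow up at the last site of $\si$. The estimate for $j=0$ gives $d(x,y)\leq2s$ and $f(y)=O(s^2)$. Hence $f_j(y)=O(ss_j)$ for $j\in\si$. So no site of $\si$ is remote or small, and $y$ converges to a point of $W_\si$.

By Corollary~\ref{cor_indep}, we have $|\si|\leq n+1$. The set $W_\si$ does not depend on the perturbation, so Lemma~\ref{lem_contr} applies to every perturbation. It shows that $\si\in P$, that all faces $V_\si^\theta$ are contractible, and that (3) holds for $\si$. If $\si$ is a vertex, then $y_t=\ga(t)$, and (2) follows from \eqref{eq_strict} and local finiteness. Thus none of the assertions fails for $\si$, a contradiction.
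\end{proof}

\section{Structure of descending links}\label{sec_links}
In this section, $X$ is CAT(0) and there is no perturbation. We fix $c_0$ and the points $z_\si$ as in Proposition~\ref{prop_faces}.

\subsection{Height functions}
Let $m$ be a non-zero positive measure on $X$ with finite support and total mass $|m|$. It defines \emph{heights} of the sites,
\[a_j=\int f_j\,dm .\]
We call $(\si,m)$ a \emph{pair} if $\si\in P$ and all sites in $\si$ have the same height $a_\si$. A \emph{descending link} of the pair is a full subcomplex of $\lk\si$ which contains every vertex with $a_j<a_\si$ and no vertex with $a_j>a_\si$. Differences of heights will be compared with
\[\Lambda_\si(m)=\int\bigl(d(z,x_\si)+s_\si\bigr)\,dm(z).\]

\begin{defn}
Let $(\si,m)$ be a pair and let $c,\eps>0$.
\begin{enumerate}
\item The pair is \emph{$\eps$-high} if some site $k$ satisfies
\[a_\si-a_k\geq\eps\,\Lambda_\si(m)\,\bigl(d(x_k,x_\si)+s_\si\bigr).\]
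\item A vertex $w$ of $\lk\si$ is \emph{$c$-central} if
\[f_j(z_{\si\cup w})-f(z_{\si\cup w})\geq c\,s_j\min\{s_j,s_\si\}\qquad\text{for all }j\notin\si\cup w .\]
\item The pair is \emph{$c$-good} if some $c$-central vertex $w$ of $\lk\si$ satisfies
\[a_\si-a_w\geq c\,\Lambda_\si(m)\max\{s_\si,s_w\}.\]
Such a vertex $w$ is called a \emph{target}.
\end{enumerate}
\end{defn}

By Proposition~\ref{prop_faces}(3), every vertex $w$ of $\lk\si$ with $s_w\geq s_\si$ is $c_0$-central.

We will show that high pairs are good. We will then collapse the descending links of a good pair to a target. The links met during this collapse are descending links of high pairs of larger dimension, which allows an induction.

\subsection{High pairs are good}
The next lemma is a quantitative form of the statement that a local minimum of the height is a global one.

\begin{lem}\label{lem_good}
For every $\eps>0$ there is $c>0$ such that, for all sufficiently small $\delta$, every $\eps$-high pair is $c$-good.
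\end{lem}

\begin{proof}
Otherwise there are $\delta\to0$ and $\eps$-high pairs $(\si,m)$ which are not $c$-good for any constant $c>0$. Blow up at the last site of $\si$, so that $x=x_\si$ and $s=s_\si$. As in the proof of Proposition~\ref{prop_faces}, the sites of $\si$ are nearby and $W_\si\neq\emptyset$. Rescale $m$ so that $\Lambda_\si(m)=s$. Then $|m|\leq1$, and we put $\mu=\lim|m|$. If $w$ is $c$-central for some constant $c>0$, then by assumption
\begin{equation}\label{eq_notgood}
\lim\frac{a_w-a_\si}{s\max\{s,s_w\}}\geq0 .
\end{equation}

\medskip\noindent\emph{Step 1: The limit function.}
Set $H=\int d_z^2\,dm(z)$, so that $a_j=H(x_j)-|m|r_j^2$. Consider the function
\[h=\lim\frac{H-H(x)}{s^2}=\mu|\cdot|^2+g\]
on $Y$. Here $g$ is a limit of convex combinations of the functions in Lemma~\ref{lem_far}(1). The identities
\[g(tq)=tg(q),\qquad g(q+v)=g(q)+g(v)\qquad(t\geq0,\ v\in E)\]
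hold for these functions up to errors $o(1)$, uniformly in $z$. Hence they hold for $g$. Moreover, $|g(q)|\leq2|q|$.

Let $\beta$ be the infimum of $g$ on the unit sphere of $C$, or $\beta=0$ if $C$ is a point. On $E\times\R$, define the linear function $\bar g(v,t)=g(v)+\beta t$ and the convex function $\bar h=\mu|\cdot|^2+\bar g$. Then $\bar h(\bar q)$ is the infimum of $h$ on the preimage of $\bar q\in\bar Y$.

Let $\bar p$ be a minimum point of $\bar h$ on $\bar W_\si$, and let $\nabla$ be the gradient of $\bar h$ at $\bar p$. In Steps 2 and 3 we prove that
\begin{equation}\label{eq_sign}
\langle\nabla,\nu_j\rangle\geq0\ \text{ for all indices $j$ active at $\bar p$, with equality for }j\in\si .
\end{equation}

\medskip\noindent\emph{Step 2: Nearby sites.}
For a nearby site $j$ we have
\[a_j-a_\si=\bigl(H(x_j)-H(x)-|m|\,d(x,x_j)^2\bigr)+|m|\,u_j(x).\]
After division by $ss_j$, the bracket converges to $g(\nu_j)$. For round $j$ this is the definition of $g$. For flat $j$, apply Lemma~\ref{lem_far}(2) at $x_j$ to the geodesic $\ga$ from $x$ to $x_j$, with $t=s/s_j$. Since $\ga(t)\to\nu_j$, the claim follows by integrating over $z$.

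If $j$ is active at $\bar p$, then $U_j(0)=2\langle\nu_j,\bar p\rangle$. Therefore
\[\lim\frac{a_j-a_\si}{ss_j}=g(\nu_j)+\mu U_j(0)=\langle\nabla,\nu_j\rangle .\]
This vanishes for $j\in\si$. If $j\notin\si$, then $W_{\si\cup j}\neq\emptyset$, so $j$ is a vertex of $\lk\si$ by Lemma~\ref{lem_contr}. It is $c_0$-central since $s_j\geq s$. Now \eqref{eq_notgood} gives \eqref{eq_sign}.

\medskip\noindent\emph{Step 3: The index $\infty$.}
Let $q\in W_\si$ be such that $U_\infty(q)=0$ and $U_j(q)>0$ for all nearby $j\notin\si$. We claim that there are small sites $w\in\lk\si$ with $x_w\to q$ which are $c$-central for a constant $c>0$.

By Corollary~\ref{cor_indep}, there is a short geodesic through $q$ with the following properties. The functions $U_j$ with $j\in\si$ vanish on it, those of the other nearby sites are positive on it, and $U_\infty$ decreases strictly from positive to negative values. Approximate it by geodesics in $X$ and apply Lemma~\ref{lem_retr}. We obtain paths in $G^{-1}(0)$. They start in $V_\si$ by Lemma~\ref{lem_contr}. They end outside $V_\si$, since $f_0$ is positive at their endpoints.

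Let $y$ be the last point of the path in $V_\si$. By local finiteness, $f_w(y)=f(y)$ for some site $w\notin\si$. This site is neither nearby nor remote, so it is small. Hence $f_0(y)=f_w(y)=o(s^2)$. Thus $y\to q$ and $x_w\to q$.

Suppose that some site $j$ with $s_w<s_j<s$ satisfies $f_j-f\leq c_0s_j^2$ at $z_{\si\cup w}$. Then $d(x_w,x_j)\leq4s_j$, and $j\in\lk\si$ by Proposition~\ref{prop_faces}(4). We replace $w$ by $j$ and repeat this as long as possible. The scale increases each time, so the process stops, and it moves the center by at most $8\delta s$ in total. The final site $w$ is small, and both $x_w$ and $z_{\si\cup w}$ converge to $q$.

This site is $c$-central for a constant $c>0$. Indeed, the required inequality holds for $s_j\leq s_w$ by Proposition~\ref{prop_faces}(3). It holds for $s_w<s_j<s$ because the process has stopped. It holds for $s_j\geq s$ because then $j$ is remote or $U_j(q)>0$. This proves the claim.

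Now \eqref{eq_notgood} gives
\[0\leq\lim\frac{a_w-a_\si}{s^2}=h(q)+\mu\rho^2 .\]
The assumptions on $q$ depend only on $\bar q$, so $\bar h(\bar q)+\mu\rho^2\geq0$. Assume that $\infty$ is active at $\bar p$. By Corollary~\ref{cor_indep} and the implicit function theorem, applied in $E$ if $\bar p\in E$, the point $\bar p$ is a limit of such points $\bar q$. Since $|\bar p|=\rho$, we conclude that
\[\langle\nabla,\nu_\infty\rangle=2\mu\rho^2+\bar g(\bar p)=\bar h(\bar p)+\mu\rho^2\geq0 .\]
This completes the proof of \eqref{eq_sign}.

\medskip\noindent\emph{Step 4: The point $\bar p$ minimizes $\bar h$ on $\bar Y$.}
Let $K\subset E\times\R$ be the convex cone generated by the active vectors $\nu_j$ and by the vectors $-\nu_j$ with $j\in\si$. For $\bar q\in\bar Y$, write $\bar q-\bar p=v_1+v_2$, with $v_1\in K$ and $v_2$ in the polar cone of $K$. By \eqref{eq_sign}, we have $\langle\nabla,v_1\rangle\geq0$.

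If $\bar p\in E$, then $K\subset E$, so $v_2$ and $\bar q$ have the same last coordinate. Hence $v_2$ is tangent to $\bar Y$ at $\bar p$ in all cases. It satisfies the linearizations of all active constraints. Since their gradients are independent, $v_2$ lies in the tangent cone of $\bar W_\si$ at $\bar p$. So $\langle\nabla,v_2\rangle\geq0$ by the choice of $\bar p$. The convexity of $\bar h$ now gives $\bar h(\bar q)\geq\bar h(\bar p)$.

Since $\bar Y$ is a cone, it also follows that $\bar h(\bar p)+\mu|\bar p|^2=\langle\nabla,\bar p\rangle=0$.

\medskip\noindent\emph{Step 5: Conclusion.}
Fix a constant $\alpha\in(0,1)$. By Step 4 and the density of strict points, there is a strict point $q\in W_\si$ with
\[h(q)\leq\inf h+\alpha^2,\qquad h(q)+\mu|q|^2\geq-\alpha .\]
By Lemma~\ref{lem_contr}, it is a limit of points $y\in V_\si$. The second inequality gives
\[H(y)+|m|f_0(y)-a_\si=H(y)-H(x)+|m|\,d(x,y)^2\geq-2\alpha s^2 .\]

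Let $k$ be any site. Let $\ga$ be a unit speed ray from $y$ through $x_k$ and put $L=d(y,x_k)$. The function $e(r)=H(\ga(r))-H(y)-|m|r^2$ is convex with $e(0)=0$. By the choice of $q$, we have $e(\alpha s)\geq-3\alpha^2s^2$. So $e(L)\geq-3\alpha sL$ if $L\geq\alpha s$. If $L\leq\alpha s$, then $e(L)\geq-9\alpha s^2$, since $H$ is $8s$-Lipschitz on $B_{4s}(x)$. Using $f_k(y)\geq f_0(y)$ and $L\leq d(x_k,x)+2s$, we obtain
\[a_k=H(y)+|m|f_k(y)+e(L)\geq a_\si-30\,\alpha s\,\bigl(d(x_k,x)+s\bigr).\]
For $30\alpha<\eps$, this contradicts the assumption that the pair is $\eps$-high.
\end{proof}

\subsection{Moving towards a target}
We denote by $[z]$ the unit mass at a point $z$.

\begin{lem}\label{lem_step}
For every $c>0$ there is $\eps>0$ such that the following holds for all sufficiently small $\delta$. Let $(\si,m)$ be $c$-good with target $w$, and put $z=z_{\si\cup w}$. Let $j\neq w$ be a vertex of $\lk\si$ with $a_j\leq a_\si$, and set
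\[\lambda_j=\frac{a_\si-a_j}{f_j(z)-f(z)},\qquad m'=m+\lambda_j[z].\]
Then $(\si\cup j,m')$ is an $\eps$-high pair.
\end{lem}

\begin{proof}
We write $A\lesssim B$ if $A$ is at most $B$ times a number depending only on $c$ and $c_0$. Put $\tau=\si\cup j$, $s=s_\si$, $\Lambda=\Lambda_\si(m)$, $M_j=\max\{s,s_j\}$, $M_w=\max\{s,s_w\}$ and
\[u=f_j(z)-f(z)>0,\qquad t=d(z,x_\tau)+s_\tau,\qquad D=d(x_w,x_\tau)+s_\tau .\]
Every face lies in the balls of its sites. Hence $d(x_\tau,x_\si)\leq4s$, and
\[t\lesssim s,\qquad D\leq t+2s_w\lesssim M_w,\qquad\Lambda_\tau(m')\leq5\Lambda+\lambda_jt .\]
The heights $a'$ defined by $m'$ are constant on $\tau$. Since $z\in V_{\si\cup w}$, we have $a'_\tau-a'_w=a_\si-a_w\geq c\Lambda M_w$. So the site $w$ shows that the new pair is high, provided that $\lambda_jtD\lesssim\Lambda M_w$. This follows from the two estimates
\begin{equation}\label{eq_two}
a_\si-a_j\lesssim\Lambda M_j,\qquad M_j\,t\,D\lesssim u\,M_w .
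\end{equation}

For the first, let $i$ be the last site of $\si$ and let $y\in V_\tau$. We claim that $|f_i-f_j|\lesssim M_j\,d_y$ on $X$. On $B_{M_j}(y)$, both functions are $6M_j$-Lipschitz, and they agree at $y$. Outside this ball, use $|d_{x_i}^2-d_{x_j}^2|\leq d(x_i,x_j)(d_{x_i}+d_{x_j})$. Integrating the claim against $m$ gives the first estimate.

We turn to the second. If $s_j\geq s$, then the centrality of $w$ gives $u\geq css_j\gtrsim tM_j$, which suffices.

Let now $s_j<s$. Then $M_j=s$, $x_\tau=x_j$ and $s_\tau=s_j$. Centrality gives $u\geq cs_j^2$, and $f(z)<0$ gives $u\geq d(z,x_j)^2-2s_j^2$. Hence $u\gtrsim t^2$. Moreover, $u\geq c_0\min\{s,s_w\}^2$ by Proposition~\ref{prop_faces}(3). If $s_w\geq s$, then $u\gtrsim st$, which suffices since $D\lesssim M_w$. If $s_w<s$, then $u\gtrsim t^2+s_w^2\gtrsim tD$, which suffices since $M_w=M_j$. This proves \eqref{eq_two}.
\end{proof}

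\subsection{Collapsibility of descending links}

\begin{lem}\label{lem_coll}
Let $\eps>0$. For all sufficiently small $\delta$, every descending link of every $\eps$-high pair is collapsible.
\end{lem}

\begin{proof}
We prove the statement for pairs $(\si,m)$ with $\dim\si=k$, for all $\eps$ simultaneously, by downward induction on $k$. For $k>n$ there are no such pairs.

Let $K$ be a descending link of an $\eps$-high pair $(\si,m)$. By Lemma~\ref{lem_good}, the pair is $c$-good for some $c=c(\eps)$. Let $w$ be a target and put $z=z_{\si\cup w}$. Then $w\in K$. We delete the other vertices $j$ of $K$ one by one, in non-decreasing order of the numbers $\lambda_j$ from Lemma~\ref{lem_step}.

Consider the moment at which $j$ is deleted. Its link $K_j$ in the current complex is the full subcomplex of $\lk(\si\cup j)$ spanned by the vertices of $K$ which are still present. Let $a'$ be the heights defined by $m'=m+\lambda_j[z]$. For every vertex $i$ of $\lk(\si\cup j)$,
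\[a'_i-a'_\si=a_i-a_\si+\lambda_j\bigl(f_i(z)-f(z)\bigr).\]
If $i\in K_j$, then $i=w$ or $\lambda_i\geq\lambda_j$, so $a'_i\leq a'_\si$. Conversely, let $a'_i<a'_\si$. Then $a_i<a_\si$, so $i\in K$. Moreover, $i=w$ or $\lambda_i>\lambda_j$, so $i\in K_j$.

Thus $K_j$ is a descending link of $(\si\cup j,m')$. By Lemma~\ref{lem_step}, this pair is $\eps'$-high for some $\eps'=\eps'(c)$. By the inductive assumption, $K_j$ is collapsible if $\delta$ is small enough in terms of $\eps'$. Hence every deletion is a collapse, and $K$ collapses to $w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_links}]
Let $v_0$ be a vertex of $P$ of maximal scale $s$, and put $o=z_{v_0}$. The measure $[o]$ defines the heights $a_v=f_v(o)$. Since $X$ is proper, only finitely many vertices lie below any given height. So we can enumerate the vertices by non-decreasing height, starting with $v_0$.

Let $v\neq v_0$ be a vertex. By Proposition~\ref{prop_faces}(3) and since $f(o)<0$,
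\[a_v-a_{v_0}\geq\max\{c_0s^2,\ d(o,x_v)^2-2s^2\}\geq\tfrac{c_0}9\bigl(d(o,x_v)+s\bigr)^2 .\]
On the other hand,
\[\Lambda_v([o])\cdot\bigl(d(x_{v_0},x_v)+s_v\bigr)\leq3\bigl(d(o,x_v)+s\bigr)^2 .\]
So the pair $(v,[o])$ is $\frac{c_0}{27}$-high. The link of $v_k$ in the full subcomplex spanned by $v_0,\dots,v_k$ is a descending link of $(v_k,[o])$. It is collapsible by Lemma~\ref{lem_coll}.
\end{proof}

\end{document}
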